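# Critical Surface of the Renormalization Group Flow in Dust Cosmology without Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The renormalization group analysis of the dust filled universe by Iguchi, Hosoya and Koike is linear and spherically symmetric. We remove both restrictions at the flat Friedmann fixed point, for spatially periodic solutions with vorticity and gravitational waves. We prove that the nearby initial data which flow to the fixed point form a Lipschitz manifold, a graph over all linear perturbations without a growing mode. Their developments are future complete and become homogeneous at sharp rates. Every other nearby solution reaches a fixed density contrast at a time comparable to $\ell^{-3/2}$, where $\ell$ is its distance from this manifold.

## I. Introduction

The renormalization group (RG) method turns the long-time behavior of a scale invariant equation into a flow on initial data, whose fixed points are the self-similar solutions [1]. When a fixed point has relevant modes, the central object is its critical surface, the set of data which still flow to it. Koike, Hara and Adachi [2] used this picture to explain the critical behavior of gravitational collapse.

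Iguchi, Hosoya and Koike [3] brought the method to cosmology. They computed the linear spherical modes around the self-similar Tolman–Bondi solutions, a family which contains the flat Friedmann (Einstein–de Sitter) universe. They found a continuum of relevant modes, which obstructed their prediction of the long-time behavior, and they left non-spherical modes open.

The nonlinear results known to us for dust near the flat Friedmann universe concern special classes of solutions. Alexander, Temple and Vogler [4] characterized its instability under smooth radial perturbations. Solutions which approach it are known in the Tolman–Bondi and Szekeres families [5] and among the Bianchi VII$_0$ models [6]. Periodic models have been built perturbatively [7]. The global theorems without symmetry use an additional stabilizing effect: a cosmological constant (Hadžić and Speck [8]), negative curvature (Fajman, Ofner and Wyatt [9]), or a polytropic pressure of index $n>3$ (Bernhardt, Fajman and Wyatt [10]).

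Here we treat pure dust, with no cosmological constant and no symmetry, on a three-torus. We construct the critical surface of the flat Friedmann fixed point and show that it gives an exact alternative:

- Gravitational waves, vorticity and the decaying mode may be chosen freely if they are small. Exactly one small value of the growing mode, a function on the torus, then gives a universe which tends to the Friedmann one.
- For any other small value, the density contrast grows like $t^{2/3}$ until it reaches a fixed size.

The precise statement is the Theorem at the end of Sec. III. The proof uses Friedrich's comoving frame equations [11] and the classical Lyapunov–Perron idea of integrating relevant modes backward in time. Elliptic estimates are combined with energy estimates, as in [8], and spatial averages are treated separately, as in [10].

Section II explains the mechanism along one flow line. Section III treats the full Einstein equations. Section IV discusses sharpness and the inhomogeneous fixed points of [3].

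## II. Renormalization group transformation — Raychaudhuri equation with shear term —

Set $8\pi G=1$. Let $u$ be the four-velocity of the dust, $t$ the proper time, $k_{ab}=\nabla_a u_b$ and $\theta=\operatorname{tr}k$. Along every flow line,

$$\dot\theta=-\operatorname{tr}k^2-\tfrac12\rho,\qquad \dot\rho=-\theta\rho. \tag{2.1}$$

These equations are invariant under $k\to L^3k(L^3t)$, $\rho\to L^6\rho(L^3t)$. The RG transformation $\mathcal R_L$ maps the values at $t=1/3$ to the scaled values at $t=1/3$. The flat Friedmann solution $k=(2/3t)I$, $\rho=4/(3t^2)$ is a fixed point. We write

$$t=\eta^3/3,\qquad k=\eta^{-3}(2I+Q/\eta),\qquad \rho=12\eta^{-6}(1+\delta),\qquad q=\operatorname{tr}Q. \tag{2.2}$$

Applying $\mathcal R_L$ amounts to evaluating $Q/\eta$ and $\delta$ at $\eta=L$. With a prime for $\partial_\eta$, Eq. (2.1) becomes

$$q'=-6\delta-\eta^{-2}\operatorname{tr}Q^2,\qquad \delta'=-\eta^{-2}q(1+\delta). \tag{2.3}$$

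Define $X=3\delta-q/\eta$ and $Y=2\delta+q/\eta$, so that $5\delta=X+Y$ and $5q/\eta=3Y-2X$. Then

$$(\eta^{-2}X)'=\eta^{-2}n_X,\qquad (\eta^3Y)'=\eta^3n_Y, \tag{2.4}$$

$$n_X=\eta^{-3}\operatorname{tr}Q^2-3\eta^{-2}q\delta,\qquad n_Y=-\eta^{-3}\operatorname{tr}Q^2-2\eta^{-2}q\delta .$$

In linear theory $X\propto L^2$ is relevant and $Y\propto L^{-3}$ is irrelevant. These are the exponents $2\alpha/3$ and $-\alpha$ of [3], with $\alpha=3$.

If $Q$ and $\eta\delta$ stay bounded, Eq. (2.4) forces

$$X(1)=-\int_1^\infty\eta^{-2}n_X\,d\eta. \tag{2.5}$$

This is one condition for each flow line. It is not closed, because $Q$ contains the shear, which is driven by gravitational waves from all other flow lines. We shall solve it together with the Einstein equations.

## III. Renormalization group for Einstein equation

Let $x$ range over a fixed flat torus $\mathbb T^3$ and label the flow lines. Put $t=1/3$ on the initial slice. Since the flow is geodesic, the metric is

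$$ds^2=-(dt-A_i(x)dx^i)^2+\gamma_{ij}(x,t)dx^idx^j, \tag{3.1}$$

with $A$ independent of $t$. The vorticity is $\frac12dA$. On the universal cover, $\mathcal R_L$ acts on the metric by $\gamma\to L^{-4}\gamma(Lx,L^3t)$ and $A\to L^{-2}A(Lx)$. The fixed point is $\gamma=\eta^4I$, $A=0$.

Take an orthonormal frame $e_a=e_a^i(\partial_i+A_i\partial_t)$ which is parallel along $u$. Let $\Gamma$ be its spatial connection coefficients and $D_a$ the corresponding derivative. Let $E,B$ be the electric and magnetic Weyl tensors, $k^\circ=k-\theta I/3$, and $\sigma$ the symmetric part of $k^\circ$. A star denotes a sum of contractions with the metric and the volume form $\epsilon$, with constant coefficients. The Ricci and Bianchi identities give [11,12]

$$\begin{aligned}
&\dot e_a^i=-k_{ab}e_b^i,\qquad \dot\Gamma=k*\Gamma+\epsilon*B,\qquad \dot k=-k^2-E-\tfrac16\rho I,\qquad\dot\rho=-\theta\rho,\\
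&\dot E-\operatorname{curl}B=-\theta E-\tfrac12\rho\sigma+k^\circ*E,\qquad \dot B+\operatorname{curl}E=-\theta B+k^\circ*B,
\end{aligned}\tag{3.2}$$

together with the constraint $D_ak_{bc}-D_bk_{ac}=(\epsilon*B)_{abc}$.

We rescale by

$$f_a=\eta^2e_a^i\partial_i,\quad \hat\gamma=\eta^{-4}\gamma,\quad A_a=A_if_a^i,\quad v_a=\eta^{-2}A_a,\quad U=(\mathcal E,\mathcal B)=\eta^6(E,B).$$

From now on $\nabla$, $\mathrm{Ric}$, $R$ and $d\Sigma$ belong to $\hat\gamma$, and components refer to its orthonormal frame $f_a$. The spatial part of $[e_a,e_b]$ gives

$$[f_a,f_b]=\eta^2(\Gamma_{abc}-\Gamma_{bac}+v_ak_{bc}-v_bk_{ac})f_c .$$

Hence

$$\eta^2D_a=\nabla_a+v_a\partial_\eta+\eta^{-3}J*,\qquad J=A*I+\eta^{-1}A*Q. \tag{3.3}$$

Let $O_j$ denote a polynomial in $(A_a,U,\delta,Q/\eta)$ whose terms have degree at least $j$, with coefficients polynomial in $1/\eta$. Let $Q_s$ be the symmetric part of $Q$, $S$ the tracefree part of $Q_s$, and $W=Q-Q_s$. Substitution in (3.2) and in the constraint gives

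$$f'=-\eta^{-2}Qf,\qquad Q'=-\mathcal E-2\delta I-\eta^{-2}Q^2, \tag{3.4}$$

$$(I+v_aP^a)U'+P^a\nabla_aU=-6\eta^{-2}(1+\delta)(S,0)+\eta^{-2}Q*U+\eta^{-3}O_2, \tag{3.5}$$

$$\nabla\wedge Q=\epsilon*\mathcal B+\eta^{-2}A*O_0. \tag{3.6}$$

Here $(\nabla\wedge Q)_{abc}=\nabla_aQ_{bc}-\nabla_bQ_{ac}$. The $P^a$ are the constant symmetric matrices with $P^a\nabla_aU=(-\operatorname{curl}\mathcal B,\operatorname{curl}\mathcal E)$.

We also need the Gauss equation. The vectors $e_a-v_au$ are tangent to a slice of constant $t$. The connection $\Gamma$, restricted to that slice, therefore has Ricci contraction $E+\frac23\rho I-\theta k+k^2+v*B$. By (3.3), $\nabla$ differs from this connection by $\eta^{-3}J*$. Thus

$$\eta^2\mathrm{Ric}=\mathcal E+8\delta I-2\eta^{-1}(Q_s+qI)+\eta^{-2}Q*Q+\eta^{-1}\nabla*J+\eta^{-2}O_2. \tag{3.7}$$

Fix an integer $N\ge3$. We write $\|\cdot\|_m$ for the Sobolev norm in $H^m(\mathbb T^3)$, and $\|\cdot\|=\|\cdot\|_N$. The symbol $\lesssim$ hides a constant depending only on $N$ and the torus. The projection $\Pi$ subtracts the $dx$-average, and $H_0^N=\Pi H^N$.

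While $|v|$ is small, (3.2) is a quasilinear symmetric hyperbolic system. By Kato's theorem [13], initial values in $H^N$ give a unique solution, continuous in time with values in $H^N$. It depends continuously on the initial values, and it extends as long as its $H^N$ norm is bounded and $|v|$ is small.

For smooth data the Einstein–dust equations have a smooth local solution [14], which must coincide with Kato's. Repeating this on later slices shows that Kato's solution is an Einstein–dust spacetime on its whole interval. Smooth data are dense, as shown next. So the identities above and the integrated inequalities below hold for all our data.

### A. Initial data and linear modes

The data are the induced metric $h$, the second fundamental form $K$, the density and the velocity:

$$(h,K,\rho,A)\in H^{N+2}\times H^{N+1}\times H^N\times H^{N+1}.$$

They satisfy

$$R(h)+(\operatorname{tr}K)^2-|K|^2=2\rho(1+|A|^2),\qquad \operatorname{div}K-d\operatorname{tr}K=-\rho\sqrt{1+|A|^2}\,A. \tag{3.8}$$

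The Friedmann data are $(I,2I,12,0)$.

Initially $\gamma=h+A\otimes A$. We take $f=\gamma^{-1/2}$, and $k_{ij}=\sqrt{1+|A|^2}K_{ij}+\nabla^h_iA_j$. The Weyl tensor is given by the Gauss and Codazzi equations of the slice. Thus all initial values for (3.2) lie in $H^N$ and depend smoothly on the data.

Denote linear perturbations by a subscript 1, and put $\pi=K_1-2h_1$. The linearization of (3.8) is

$$R_1+8\operatorname{tr}\pi-2\rho_1=0,\qquad \operatorname{div}\pi-d\operatorname{tr}\pi+12A_1=0.$$

The left sides can take any values in $H^N$. The first is adjusted by $\rho_1$, and the average of the second by a constant $A_1$. The rest of the second is adjusted by $\pi_{ij}=\partial_i\xi_j+\partial_j\xi_i-\frac23(\operatorname{div}\xi)I_{ij}$, because $\Delta+\frac13d\operatorname{div}$ is invertible on vector fields of zero average.

By the implicit function theorem, the solutions of (3.8) near the Friedmann data form a smooth Hilbert manifold. Mollifying $(h,K,A)$ and restoring (3.8) by the same three corrections gives smooth data, by elliptic regularity. Hence smooth data are dense.

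We define the *growing amplitude* of the data by

$$z=\Pi X(1)=\Pi(\rho/4-\theta)\big|_{t=1/3}\in H_0^N. \tag{3.9}$$

Its linearization is $R_1/8-\operatorname{div}A_1$. For $h_1=2\psi I$, $\pi=0$, $A_1=0$ this equals $-\frac12\Delta\psi$, so it maps onto $H^N_0$. Its kernel $\mathcal S$ is the space of all linear perturbations without a growing mode. It contains the gravitational waves, the vorticity modes, the decaying modes and the gauge modes.

Let $y$ be the orthogonal projection onto $\mathcal S$ of the deviation of the data from the Friedmann data. By the inverse function theorem, $(y,z)\in\mathcal S\times H_0^N$ are smooth coordinates on the data near the fixed point. We write $\|y\|$ for the data norm of $y$, and $\varepsilon=\|y\|+\|z\|$.

### B. Flow of one solution

For $T\ge1$ put $w=1+\eta^3/T^2$ and $\nu=w/\eta^2$. The first term of $w$ allows for gravitational waves, and the second for a growing mode. On $[1,T]$,

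$$1\le w\le2\eta,\qquad \int_1^T\nu\,d\eta\le\tfrac32 .$$

Define

$$\mathcal N_T=\sup_{1\le\eta\le T}\Big\{\|f-I\|+\|A\|+\|U\|+w^{-1}\big(\|Q\|+\eta\|\delta\|\big)\Big\}. \tag{3.10}$$

This is continuous and nondecreasing in $T$. The solution extends as long as $\mathcal N_T$ stays small, since $\Gamma$ then obeys a linear ordinary differential equation with controlled coefficients.

Suppose that $\mu=\mathcal N_T\le\mu_0$, where $\mu_0$ is a small constant. Then $\|O_j\|\lesssim\mu^j$, and (3.7) gives $\|\mathrm{Ric}\|_{N-1}\lesssim\mu\eta^{-2}$. We use three estimates, which are proved in Appendix A.

**(a) Energy.** If $(I+v_aP^a)V'+P^a\nabla_aV=F$ and $m\in\{N-1,N\}$, then

$$\|V(\eta)\|_m\lesssim\|V(1)\|_m+\int_1^\eta\|F\|_m .$$

**(b) Averages.** Let $\vartheta^i$ be the $\hat\gamma$-harmonic one-form cohomologous to $dx^i$. Put $Z^i=\nabla\vartheta^i$ and

$$M(F)^{ij}=\int F(\vartheta^i,\vartheta^j)\,d\Sigma=\int F_{ab}\,\Xi^{ij}_{ab}\,dx .$$

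The fields $\vartheta,\Xi\in H^N$ are smooth functions of $f\in H^N$, and

$$M(\mathrm{Ric})^{ij}=-\int\langle Z^i,Z^j\rangle d\Sigma,\qquad \|Z\|_0\lesssim\|\mathrm{Ric}\|_0,\qquad \Big|\int R\,d\Sigma\Big|\lesssim\|\mathrm{Ric}\|_0^2 .$$

For two frames $f,\tilde f$ near $I$,

$$\|Z-\tilde Z\|_0\lesssim\|\mathrm{Ric}-\widetilde{\mathrm{Ric}}\|_0+\|f-\tilde f\|\,\|\widetilde{\mathrm{Ric}}\|_0 .$$

**(c) Ellipticity.** For any matrix field $F$,

$$\|F\|\lesssim\|\nabla\wedge F\|_{N-1}+\|\operatorname{tr}F\|+\|F-F_s\|+|M(F_s)| .$$

The harmonic forms are needed because $f-I$ does not decay. Coordinate averages would leave errors which are not integrable in time.

Put $\beta=\varepsilon+\|\Pi X(T)\|+\mu^2$. We show that $\mathcal N_T\lesssim\beta$.

*Density and expansion.* We have $\|n_X\|+\|n_Y\|\lesssim\mu^2w^2\eta^{-3}$. Integrating (2.4) forward for $Y$, and backward from $T$ for $\Pi X$, gives

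$$\|Y\|\lesssim\varepsilon\eta^{-3}+\mu^2w^2\eta^{-2},\qquad \|\Pi X\|\lesssim\frac{\eta^2}{T^2}\|\Pi X(T)\|+\mu^2\Big(\frac1{\eta^2}+\frac{\eta^2}{T^2}\Big). \tag{3.11}$$

The average of $X$ needs no tuning. The trace of (3.7) reads

$$\eta^2R=8X+\eta^{-2}Q*Q+\eta^{-1}\nabla*J+\eta^{-2}O_2 ,$$

and the term $\nabla*J$ is a divergence. By (b), $|\int X\,d\Sigma|\lesssim\mu^2w^2\eta^{-2}$. Using $w\le2\eta$, we obtain $\|X\|+\|Y\|\lesssim\beta w/\eta$. Hence

$$\|q\|+\eta\|\delta\|\lesssim\beta w. \tag{3.12}$$

*Vorticity.* By (3.4), $W'$ is the antisymmetric part of $-\eta^{-2}Q^2$. Hence $\|W\|\lesssim\varepsilon+\mu^2\int_1^\eta\nu w\lesssim\beta w$.

*Average shear.* Eliminating $\mathcal E$ between (3.4) and (3.7) gives

$$Q_s'+\frac2\eta Q_s=-\eta^2\mathrm{Ric}+2XI+\eta^{-2}Q*Q+\eta^{-1}\nabla*J+\eta^{-2}O_2 .$$

Put $\bar Q=M(Q_s)$. We apply $M$, use (b), and integrate the $J$ term by parts:

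$$\bar Q'+\frac2\eta\bar Q=2M(XI)+r, \tag{3.13}$$

$$r=\eta^2\!\int\langle Z,Z\rangle d\Sigma+\eta^{-1}\!\int J*\vartheta*Z\,d\Sigma+\eta^{-2}M(Q*Q+O_2)+\int Q_s\,\Xi'\,dx. \tag{3.14}$$

Since $\|Z\|_0\lesssim\mu\eta^{-2}$ and $\|\Xi'\|\lesssim\|f'\|\lesssim\mu\nu$, we have $|r|\lesssim\mu^2w^2\eta^{-2}$. So the right side of (3.13) is $\lesssim\beta w/\eta$. Multiplying by $\eta^2$ and integrating gives $|\bar Q|\lesssim\beta w$.

*Weyl tensor.* Estimate (c) and Eq. (3.6) now give $\|Q\|\lesssim\|U\|+\beta w$. Applying (a) to (3.5),

$$\|U(\eta)\|\lesssim\varepsilon+\int_1^\eta\big(s^{-2}\|Q\|+\mu^2\nu\big)ds\lesssim\beta+\int_1^\eta s^{-2}\|U\|\,ds .$$

Gronwall's inequality yields $\|U\|\lesssim\beta$. Then $\|Q\|\lesssim\beta w$, and (3.4) gives $\|f-I\|\lesssim\beta$.

Thus $\mathcal N_T\lesssim\beta$, and the term $\mu^2=\mathcal N_T^2$ can be absorbed. Moreover, $X=5\delta-Y$ and (3.11) give $\|\Pi X(T)\|\lesssim\|\delta(T)\|+\varepsilon+\mu^2$. We have proved the following.

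**Lemma 1.** *If $\mathcal N_T\le\mu_0$, then*

$$\mathcal N_T\lesssim\varepsilon+\min\{\|\Pi X(T)\|,\|\delta(T)\|\}.$$

### C. Flow of two solutions

Take two solutions with $\mathcal N_T,\tilde{\mathcal N}_T\le\mu\le\mu_0$. Write $[F]=F-\tilde F$ for the difference of components, and put

$$\ell=\|[y]\|+\|[z]\|,\qquad \mathcal D=\ell+\sup_{1\le\eta\le T}\eta^{-3}\big(\|[Q]\|+\eta\|[\delta]\|+\|[U]\|_{N-1}\big).$$

We now let $\beta=\ell+\mu\mathcal D$, and show that $\mathcal D\lesssim\beta$. The Weyl tensor is measured with one derivative less, and (c) recovers this derivative for $Q$.

From (3.4) and Gronwall's inequality, $\|[f]\|\lesssim\eta^2\mathcal D$. It follows that

$$\|[J]\|\lesssim\eta^2\mathcal D,\qquad \|[O_2]\|_{N-1}\lesssim\mu\eta^3\mathcal D,\qquad \|[\Xi']\|\lesssim\eta\mathcal D .$$

Equation (3.7) and estimate (b) give $\|[\mathrm{Ric}]\|_0+\|[Z]\|_0\lesssim\eta\mathcal D$.

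*Density, expansion and vorticity.* We have $\|[n_X]\|+\|[n_Y]\|\lesssim\mu w\mathcal D$. Integrating (2.4) forward,

$$\|\eta^{-2}[X](\eta)-[X](1)\|\lesssim\mu\mathcal D,\qquad \|[Y]\|\lesssim\ell\eta^{-3}+\mu\eta^2\mathcal D. \tag{3.15}$$

Hence $\|[q]\|+\eta\|[\delta]\|\lesssim\beta\eta^3$. The equation for $W$ gives $\|[W]\|\lesssim\ell+\mu\mathcal D\int_1^\eta\nu s^3ds\lesssim\beta\eta^3$.

*Average shear.* The differences of the four terms in (3.14) are bounded, in order, by constant multiples of

$$\mu\eta\mathcal D,\qquad\mu\mathcal D,\qquad\mu w\eta\mathcal D,\qquad\mu w\eta\mathcal D .$$

Also $|[M(XI)]|\lesssim\|[X]\|+\mu\|[f]\|\lesssim\beta\eta^2$. Thus (3.13) gives $|[\bar Q]|\lesssim\beta\eta^3$.

*Weyl tensor.* We apply (c) to $[Q]$ in the geometry of the first solution. Changing $\nabla$ and $M$ from one solution to the other costs $\|[f]\|\,\|\tilde Q\|\lesssim\mu\eta^3\mathcal D$. With (3.6) we find

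$$\|[Q]\|\lesssim\|[U]\|_{N-1}+\beta\eta^3. \tag{3.16}$$

The difference $[U]$ satisfies the equation in (a). Its source $F$ is the difference of the right sides of (3.5), minus $[v_a]P^a\tilde U'+P^a[\nabla_a]\tilde U$. Since $\|\tilde U\|+\|\tilde U'\|_{N-1}\lesssim\mu$,

$$\|F\|_{N-1}\lesssim\eta^{-2}\|[Q]\|+\mu\eta^2\mathcal D\lesssim\eta^{-2}\|[U]\|_{N-1}+\beta\eta^2 .$$

By (a) and Gronwall's inequality, $\|[U]\|_{N-1}\lesssim\beta\eta^3$. By (3.16), $\|[Q]\|$ obeys the same bound.

Therefore $\mathcal D\lesssim\ell+\mu\mathcal D$, which gives $\mathcal D\lesssim\ell$ for small $\mu_0$. Inserting this in (3.15) proves the following.

**Lemma 2.** *If $\mathcal N_T,\tilde{\mathcal N}_T\le\mu\le\mu_0$, then on $[1,T]$*

$$\|\eta^{-2}[X](\eta)-[X](1)\|\lesssim\mu\ell,\qquad \|[Y]\|\lesssim(\eta^{-3}+\mu\eta^2)\ell,\qquad \|[\delta]\|\lesssim\eta^2\ell .$$

### D. Critical surface

We first solve a version of (2.5) on a finite interval. Define

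$$\Phi_T(y,z)=\int_1^T\eta^{-2}\,\Pi n_X\,d\eta,\qquad\text{so that}\qquad T^{-2}\Pi X(T)=z+\Phi_T(y,z).$$

If $\mathcal N_T\le\mu_0$, then $\|\Phi_T\|\lesssim\mathcal N_T^2$. By Lemma 2, after decreasing $\mu_0$, two such solutions satisfy $\|[\Phi_T]\|\le\frac12\ell$.

Fix a small $y$. Call $T$ *admissible* if there is a $z_T$ whose solution exists on $[1,T]$ with $\mathcal N_T\le\mu_0$ and $z_T+\Phi_T(y,z_T)=0$. In that case $\varepsilon\lesssim\|y\|+\mathcal N_T^2$ and $\Pi X(T)=0$. Lemma 1 then gives

$$\mathcal N_T\lesssim\|y\|,\qquad\|z_T\|\lesssim\|y\|^2. \tag{3.17}$$

In particular $\mathcal N_T\le\mu_0/2$. The time $T=1$ is admissible, with $z_1=0$.

Suppose $T$ is admissible. By continuous dependence there is a closed ball around $z_T$ on which $\mathcal N_{T'}\le\mu_0$ for all $T'\ge T$ close to $T$. On this ball $z\mapsto-\Phi_{T'}(y,z)$ is a $\frac12$-contraction. It displaces the center by an amount tending to zero as $T'\to T$, so it has a fixed point in the ball. Hence all $T'\geq T$ close to $T$ are admissible.

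Let $[1,T_*)$ be the largest half-open interval of admissible times. For $T<T'<T_*$, the contraction estimate on $[1,T]$ and the bound on $n_X$ give

$$\|z_T-z_{T'}\|\lesssim\int_T^{T'}\big(\eta^{-5}+\eta\,T'^{-4}\big)d\eta .$$

So $z_T$ has a limit $z_*$ as $T\to T_*$, whether $T_*$ is finite or not. By continuous dependence and the extension criterion, the solution with data $(y,z_*)$ exists on $[1,T_*)$ and has $\mathcal N_T\lesssim\|y\|$ for all $T<T_*$.

If $T_*$ were finite, this solution would extend beyond $T_*$. By continuity $T_*$ would be admissible, and so would slightly larger times. This is a contradiction, so $T_*=\infty$. We set $\Psi(y)=z_*$.

*Flow on the surface.* Letting $T\to\infty$ in (3.10) gives

$$\|f-I\|+\|A\|+\|U\|+\|Q\|+\eta\|\delta\|\lesssim\|y\|\qquad(\eta\ge1). \tag{3.18}$$

So (2.5) holds, and $\|n_X\|+\|n_Y\|\lesssim\|y\|^2\eta^{-3}$. We integrate (2.4) backward from infinity for $X$ and forward for $Y$:

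$$\|\delta\|+\eta^{-1}\|q\|\lesssim\|y\|\eta^{-3}+\|y\|^2\eta^{-2}. \tag{3.19}$$

By (3.4), $\hat\gamma$ converges in $H^N$ to a metric $\gamma_\infty$, with error $\lesssim\|y\|/\eta$. This metric is flat, because $\mathrm{Ric}\to0$.

Apply Lemma 2 to two such solutions, with $\mu\lesssim\|y\|+\|\tilde y\|$, and let $\eta\to\infty$. This gives $\|[z]\|\lesssim\mu(\|[y]\|+\|[z]\|)$, and the last term can be absorbed. So $\Psi$ is Lipschitz.

These spacetimes are future complete. Consider a future directed causal geodesic with tangent $p$ and affine parameter $\lambda$, and let $e=-g(p,u)>0$. The symmetric part of $k$ is positive definite, so $de/d\lambda=-k(p,p)\le0$. Also $dt/d\lambda=e+A(p)$ lies between $e/2$ and $2e$. The slices are compact, so $t\to\infty$ along an inextendible geodesic. Hence $\lambda\to\infty$.

*Flow off the surface.* Fix a small $\delta_0$, and take data with $\varepsilon\ll\delta_0$ and $\ell=\|z-\Psi(y)\|>0$. As long as $\|\delta\|\le\delta_0$, Lemma 1 and continuity in $T$ give $\mathcal N_T\lesssim\delta_0$. The solution therefore cannot break down before $\|\delta\|$ reaches $\delta_0$.

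Let $\delta_c$ be the density contrast of the solution with data $(y,\Psi(y))$. Then $\|\delta_c\|\le\delta_0/2$. Since $5\delta=X+Y$, Lemma 2 gives

$$\Big\|\Pi(\delta-\delta_c)-\tfrac15\eta^2\big(z-\Psi(y)\big)\Big\|\lesssim(\delta_0\eta^2+\eta^{-3})\ell,\qquad\|\delta-\delta_c\|\lesssim\eta^2\ell. \tag{3.20}$$

For small $\delta_0$, it follows that $\|\delta-\delta_c\|\ge\eta^2\ell/10$ once $\eta$ exceeds a fixed constant $\eta_1$. So $\|\delta\|$ reaches $\delta_0$ at a finite first time $\eta_e$.

At that time $\delta_0/2\le\|\delta-\delta_c\|\le3\delta_0/2$. The second bound in (3.20) gives $\delta_0\lesssim\eta_e^2\ell$. The reverse inequality follows from the lower bound if $\eta_e\ge\eta_1$, and from $\ell\lesssim\delta_0$ otherwise.

We have proved our main result.

**Theorem.** *Fix a flat three-torus and an integer $N\ge3$. For every sufficiently small $\delta_0>0$ there are $\varepsilon_0>0$ and a map $\Psi$ from the ball $\|y\|\le\varepsilon_0$ of $\mathcal S$ to $H^N_0$, with*

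$$\|\Psi(y)\|\lesssim\|y\|^2,\qquad\|\Psi(y)-\Psi(\tilde y)\|\lesssim(\|y\|+\|\tilde y\|)\,\|y-\tilde y\|,$$

*such that all Einstein–dust data $(y,z)$ with $\|y\|,\|z\|\le\varepsilon_0$ obey the following alternative.*

*(i) If $z=\Psi(y)$, the solution exists for all $t\ge1/3$ and is future causally geodesically complete. There is a flat metric $\gamma_\infty$ such that*

$$\big\|(3t)^{-4/3}\gamma-\gamma_\infty\big\|+\big\|\tfrac32tk-I\big\|\lesssim\|y\|\,t^{-1/3},$$

$$\big\|\tfrac34t^2\rho-1\big\|+\big\|\tfrac12t\theta-1\big\|\lesssim\|y\|\,t^{-1}+\|y\|^2t^{-2/3}.$$

*In Cartesian coordinates for $\gamma_\infty$, the fields $\mathcal R_L(\gamma,A,k,\rho)$ converge uniformly to the flat Friedmann fixed point as $L\to\infty$.*

*(ii) If $\ell=\|z-\Psi(y)\|>0$, the solution exists up to a finite first time $t_e$ at which $\|\frac34t^2\rho-1\|=\delta_0$. It obeys (3.20) until then, and*

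$$(\delta_0/\ell)^{3/2}\lesssim t_e\lesssim(\delta_0/\ell)^{3/2}.$$

## IV. Summary and Discussions

We have determined the nonlinear RG flow near the flat Friedmann fixed point of the dust filled universe, with no symmetry assumption. The infinitely many relevant modes do not prevent prediction here. They combine into the single function $z-\Psi(y)$, which fixes the profile of the growing contrast, up to the error in (3.20), and the time at which it becomes appreciable. Since $\Psi$ vanishes to second order, every linear perturbation without a growing mode is tangent to a curve of exact, future complete solutions.

The exponents $1/3$ and $2/3$ in (i) cannot be improved. Take a non-tilted Bianchi VII$_0$ dust model which is not locally rotationally symmetric, describing a circularly polarized standing wave of small amplitude on the torus. Its $X$ is constant in space, so Lemma 1 gives $\mathcal N_T\lesssim\varepsilon$ for all $T$. By (ii) it lies on the critical surface.

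For these models, Theorem 3.1 and Eq. (3.33) of [6] show that the Hubble normalized shear oscillates with amplitude of exact order $t^{-1/3}$. They also show that $1-3\rho/\theta^2$ is of exact order $t^{-2/3}$. This is slower than the rate $t^{-1}$ of the linear decaying mode, and it comes from the term $\operatorname{tr}Q^2$ in (2.4). The Hubble normalized Weyl tensor of these models has a nonzero limit [6], so the convergence in (i) cannot be extended to the curvature.

The Theorem also bears on the inhomogeneous fixed points of [3], which are labeled by two constants $c$ and $p$. Appendix B shows that for $c=0$ and every $p<0$, a world tube around the center of the fixed point is part of a periodic solution on the critical surface. The Theorem classifies all small perturbations of that solution, spherical or not.

We have not treated the untruncated fixed points on $\mathbb R^3$, the case $c\ne0$, or the evolution after $t_e$.

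## Appendix A: Energy and elliptic estimates

**Proof of (a).** Define

$$\mathcal H^2=\sum_{j\le m}\int\big\langle\nabla^jV,(I+v_aP^a)\nabla^jV\big\rangle d\Sigma .$$

Since $f-I$ and $v$ are small in $H^N$, $\mathcal H$ is equivalent to $\|V\|_m$. The $P^a$ are symmetric and parallel, so $\int\langle V,P^a\nabla_aV\rangle d\Sigma=0$. The same holds with $\nabla^jV$ in place of $V$. By (3.4), and because the dimension is three,

$$[\partial_\eta,\nabla]V=\eta^{-2}(Q*\nabla V+\nabla Q*V),\qquad[\nabla,\nabla]V=\mathrm{Ric}*V,\qquad d\Sigma'=\eta^{-2}q\,d\Sigma .$$

Commuting $\nabla^j$ through the equation therefore produces only terms of the types

$$\eta^{-2}\nabla^iQ*\nabla^{j-i}V,\qquad\nabla^i\mathrm{Ric}*\nabla^{j-1-i}V,\qquad\nabla^iv*\nabla^{j-i}V'\quad(i\ge1),$$

possibly multiplied by $v$. We have

$$\eta^{-2}\|Q\|+\|\mathrm{Ric}\|_{N-1}+\|v\|+\|v'\|\lesssim\mu\nu .$$

The equation itself gives $\|V'\|_{m-1}\lesssim\|V\|_m+\|F\|_{m-1}$. The Sobolev product inequalities, valid since $N\ge3$, yield $\mathcal H'\lesssim\mu\nu\mathcal H+\|F\|_m$. Since $\int\nu\le3/2$, this proves (a).

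**Proof of (b).** Write $\vartheta^i=dx^i+d\varphi^i$, where $\varphi^i$ has zero average. The harmonic condition is a linear elliptic equation for $\varphi^i\in H^{N+1}$, invertible at $f=I$. So $\vartheta$ and $\Xi$ depend smoothly on $f$, and $\|Z\|_{L^\infty}\lesssim\|Z\|_{N-1}\lesssim\mu$.

Put $\Theta^{ij}=\langle\vartheta^i,\vartheta^j\rangle$. Bochner's formula is

$$\partial_k\big(\sqrt{\hat\gamma}\,\hat\gamma^{kl}\partial_l\Theta^{ij}\big)=2\sqrt{\hat\gamma}\,\big(\langle Z^i,Z^j\rangle+\mathrm{Ric}(\vartheta^i,\vartheta^j)\big). \tag{A1}$$

Its integral is the formula for $M(\mathrm{Ric})$.

The $\vartheta^i$ are differentials of local coordinates in which $\Theta$ is the inverse metric and $-Z$ gives the Christoffel symbols. Hence $Z$ is linear in $\partial\Theta$, with coefficients which are smooth functions of $f$ and $\vartheta$. Testing (A1) with $\Pi\Theta$ and using the Poincaré inequality,

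$$\|Z\|_0\lesssim\|\partial\Theta\|_0\lesssim\mu\|Z\|_0+\|\mathrm{Ric}\|_0 .$$

Thus $\|Z\|_0+\|\partial\Theta\|_0\lesssim\|\mathrm{Ric}\|_0$.

Next, $R=(\Theta^{-1})_{ij}\mathrm{Ric}(\vartheta^i,\vartheta^j)$. Replacing $\Theta^{-1}$ by its average changes $\int R\,d\Sigma$ by $\lesssim\|\partial\Theta\|_0\|\mathrm{Ric}\|_0$. The remaining integral is a combination of the $M(\mathrm{Ric})^{ij}$. This gives the bound on $\int R\,d\Sigma$.

Finally, subtract the equations (A1) for two frames and test with $\Pi[\Theta]$. This gives

$$\|\partial[\Theta]\|_0\lesssim\mu\|[Z]\|_0+\|[\mathrm{Ric}]\|_0+\|[f]\|\,\|\widetilde{\mathrm{Ric}}\|_0 .$$

Together with $\|[Z]\|_0\lesssim\|\partial[\Theta]\|_0+\|[f]\|\,\|\partial\tilde\Theta\|_0$, this proves the difference estimate.

**Proof of (c).** Suppose $\xi\ne0$ and $\xi_aF_{bc}=\xi_bF_{ac}$, with $F$ symmetric and tracefree. Then $F$ is a multiple of $\xi\otimes\xi$, and hence zero. Fourier series therefore give (c) for $f=I$. Replacing $\partial$ by $\nabla$, and $\int dx$ by $M$, causes errors $\lesssim\mu\|F\|$, which are absorbed.

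## Appendix B: Tolman–Bondi solution with self-similarity

The marginally bound Tolman–Bondi solution with bang time $b(r)$ has areal radius $r[3(t-b)]^{2/3}$, flat slices of constant $t$, and

$$1+\delta=\frac{t^2}{(t-b)\big(t-b-\frac23r\,\partial_rb\big)}. \tag{B1}$$

For $b=pr^3$ it is the fixed point $c=0$ of [3], with $\alpha=3$.

Take instead $b=pr^3\chi(r/r_0)$, where $\chi$ is smooth, equals 1 on $[0,1]$, and vanishes on $[2,\infty)$. This solution agrees with the fixed point for $r\le r_0$ and with the Friedmann universe for $r\ge2r_0$. For small $r_0$ it can be placed in the torus.

Use the areal radius at $t=1/3$ as the radial coordinate. This changes the Cartesian coordinates $x$, with $|x|=r$, by $O(r_0^{1/2})$ in $H^5$. The data then have $h=I$ and $A=0$. The fields $K-2I$ and $\rho-12$ are smooth functions of

$$b,\qquad r\,\partial_rb,\qquad r^{-1}(\partial_rb)\,x\otimes x,$$

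and they vanish when these three vanish.

Each of the three has the form $r_0^3\,G(x/r_0)$ with $G$ of compact support. Near the origin $G$ is homogeneous of degree 3, so $G\in H^4$. Their $H^4$ norms are therefore $O(r_0^{1/2})$.

So for $N=3$ the data satisfy $\varepsilon=O(r_0^{1/2})$, and (B1) gives $\|\delta\|=O(r_0^{1/2})$ uniformly for $t\ge1/3$. For small $r_0$ this excludes alternative (ii), and the solution lies on the critical surface.
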